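\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hull}{\operatorname{hull}}

\begin{document}
\title{Convex bodies quasi-isometric to symmetric spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{convex body, Hilbert metric, quasi-isometry, face lattice, Hermitian matrix, building}

\begin{abstract}
If the Hilbert geometry of a convex body is quasi-isometric to an irreducible symmetric space of noncompact type and rank at least 2, then the body is projectively equivalent to a section of a cone of positive semidefinite Hermitian matrices over $\R$, $\mathbb C$, $\mathbb H$ or $\mathbb O$. No group action and no regularity of the boundary are assumed.
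\end{abstract}
\maketitle

\section{Introduction.}

Let $C$ be a convex body in $\R^N$ and let $K\subset V=\R^{N+1}$ be the cone over it. Write $x\le y$ when $y-x\in K$. A \textit{face} of $K$ is a convex subcone $F$ such that $0\le x\le y\in F$ implies $x\in F$. The faces form a lattice, which is also the face lattice of $C$. For $x,y$ in the interior of $K$ put
\[
\delta(x,y)=\min\{t: x\le e^ty\},\qquad d(x,y)=\delta(x,y)+\delta(y,x).
\]
Then $d$ depends only on the rays of $x$ and $y$, so it is a metric on the interior $\Omega$ of $C$. The space $(\Omega,d)$ is the \textit{Hilbert geometry} of $C$, and it is a projective invariant. A \textit{quasi-isometry} is a map that preserves distances up to a bounded factor and a bounded additive error, and whose image comes within a bounded distance of every point. We ask when the quasi-isometry class of $\Omega$ is enough to recover $C$.

\begin{example}\label{herm}
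Let $K$ be the cone of positive semidefinite Hermitian $n\times n$ matrices over $\mathbb F=\R,\mathbb C$ or $\mathbb H$, or over $\mathbb O$ with $n=3$. We call these the Hermitian cones. Here $\Omega$ is the symmetric space of $SL_n(\mathbb F)$, which means $E_{6(-26)}$ in the last case, and it has rank $n-1$. The metric $d$ is an invariant Finsler metric, so it is bi-Lipschitz to the Riemannian one.
\end{example}

\begin{example}\label{soft}
The Hilbert geometry of any polytope is bi-Lipschitz to Euclidean space \cite{Be}. That of any body with smooth, positively curved boundary is bi-Lipschitz to hyperbolic space \cite{CV1}. That of a product of bodies is bi-Lipschitz to the product of their geometries \cite{Ve}. So flat, rank 1 and reducible symmetric spaces can be quasi-isometric to bodies that are not symmetric.
\end{example}

We prove that the remaining symmetric spaces are rigid (Theorem \ref{main}): \textit{if $\Omega$ is quasi-isometric to an irreducible symmetric space of noncompact type and rank at least 2, then $K$ is a Hermitian cone}. So no deformation of these bodies, however irregular, keeps their large scale geometry. Also, no other symmetric space of this kind is quasi-isometric to a Hilbert geometry.

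Colbois and Verovic \cite{CV2} characterized the polytopes by their quasi-isometry class, and Benoist \cite{B} characterized the Gromov hyperbolic bodies. In higher rank, Zimmer \cite{Z} proved that an irreducible body is symmetric if every segment lies in a properly embedded simplex of dimension at least 2 and a discrete group of projective maps acts cocompactly. His proof rests on the dynamics of that group. Isometries of Hilbert geometries were determined by Walsh \cite{W}. We know of no earlier higher rank theorem that assumes only a quasi-isometry.

The link between the metric and the shape of $C$ is the face lattice. Labardini-Fragoso, Neumann-Coto and Takane \cite{LNT} studied the bodies whose faces form a projective space. They showed that in the desarguesian case such a body is homeomorphic, face by face, to one in Example \ref{herm}. Our main task, in Sections 2 and 3, is to derive their hypothesis from a quasi-isometry. Section 4 supplies the linear form of their conclusion, which we need in order to finish.

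We use the asymptotic cones of Kleiner and Leeb \cite{KL}. The idea of comparing the branching of a building with a polyhedral structure on its top-dimensional discs comes from the work of Bowditch \cite{Bo} and Haettel \cite{H} on median spaces. Here tropical convexity \cite{DS} takes the place of medians. Linear maps that preserve patterns of walls were studied by Fisher and Whyte \cite{FW}.

Let $\E=\R^{r+1}/\R(1,\dots,1)$, with the norm $\max_l t_l-\min_l t_l$. Suppose that $e_0,\dots,e_r\in K$ have an interior sum, while every sum that omits one of them lies in $\partial K$. Their positive combinations form a (properly embedded) $r$-\textit{simplex} $S\subset\Omega$. Supporting functionals at the partial sums give a dual basis, so $K$ meets the span of the $e_l$ exactly in the cone they generate. Hence $t\mapsto\sum e^{t_l}e_l$ is an isometry from $\E$ onto $S$. For a proper nonempty set $I$ of indices, let $F_I$ be the face of $K$ generated by $\sum_{l\in I}e_l$. We call these the \textit{faces of} $S$. Note that $F_I\subset F_J$ if and only if $I\subset J$.

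For $0\ne p\in\partial K$ and an interior point $u$, let $\rho_p(t)=p+e^{-t}u$ $(t\geq0)$ be the \textit{straight ray} to $p$.

\begin{lemma}\label{basic}
(a) If $d(x_i,y_i)\le D$ for all $i$, then the convex hulls of the $x_i$ and of the $y_i$ are at Hausdorff distance at most $D$. So the $D$-neighborhood of a convex set is convex.

(b) If $p$ and $q$ generate the same face, then $d(\rho_p(t),\rho_q(t))$ is bounded, whatever the points $u$. If $\rho_p$ stays at bounded distance from a simplex $S$, then $p$ generates a face of $S$.
\end{lemma}

\begin{proof}
For (a), rescale so that $y_i\le x_i\le e^Dy_i$ and take positive combinations. For (b), note that $p$ and $q$ generate the same face exactly when $c^{-1}q\le p\le cq$ for some $c$. This gives the first claim. It also shows that two convergent sequences in $C$ at bounded Hilbert distance have limits that generate the same face, which gives the second.
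\end{proof}

\section{Asymptotic cones defining buildings.}

In this section and the next, $X$ is an irreducible symmetric space of noncompact type and rank $r\ge2$, and $\Phi:X\to\Omega$ is a quasi-isometry. A \textit{flat} is an $r$-dimensional flat of $X$.

Fix a nonprincipal ultrafilter $\omega$, points $o_k\in X$ and scales $\lambda_k\to\infty$. Let $\Delta$ be the ultralimit of the spaces $(X,o_k)$ with distances divided by $\lambda_k$. We use the following facts.

\begin{itemize}
\item[(B1)] $\Delta$ is a thick Euclidean building with the Weyl group of $X$, and nonempty ultralimits of flats are apartments. Every hyperplane $H$ of an apartment $A$ that is parallel to a mirror of the Weyl group is a \textit{wall}: it lies in another apartment that does not coincide with $A$ near any point of $H$ \cite[\S5.2]{KL}.
\item[(B2)] $\Delta$ contains no topological $(r+1)$-cube \cite{K}.
\item[(B3)] A sphere with center $z$ in an apartment is not null-homotopic in $\Delta-\{z\}$ \cite[\S6.2]{KL}.
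\end{itemize}

On the other side, let $u_k\in K$ represent $\Phi(o_k)$. Let $\cK$ be the set of sequences $x=(x_k)$ in the interior of $K$ such that $\delta(x_k,u_k)$ and $\delta(u_k,x_k)$ are $O(\lambda_k)$. Put $\delta(x,y)=\lim_\omega\delta(x_k,y_k)/\lambda_k$, and identify $x$ with $y$ when $\delta(x,y)=\delta(y,x)=0$. Write $x\le y$ when $\delta(x,y)\le0$, and define
\[
x\oplus y=(x_k+y_k),\qquad x+a=(e^{a\lambda_k}x_k)\quad(a\in\R).
\]
Then $\delta(x+a,y)=\delta(x,y)+a$ and $\delta(x\oplus y,z)=\max(\delta(x,z),\delta(y,z))$.

Linear forms $\xi_k\ge0$ on $K$ with $\xi_k(u_k)=1$ give a \textit{functional} $h(x)=\lim_\omega\lambda_k^{-1}\log\xi_k(x_k)$. It satisfies $h(x\oplus y)=\max(h(x),h(y))$ and $h(x+a)=h(x)+a$. For given $x$ and $y$, the maximum of $h(x)-h(y)$ over all functionals is attained and equals $\delta(x,y)$.

The quotient $\cP=\cK/\R$, with $d(x,y)=\delta(x,y)+\delta(y,x)$, is the asymptotic cone of $\Omega$. The map $\Phi$ induces a bi-Lipschitz homeomorphism $\Delta\to\cP$, and we identify the two spaces.

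The \textit{hull} of $x_1,\dots,x_m$ is the set of points $\bigoplus_i(x_i+a_i)$, or its image in $\cP$. It is the ultralimit of the ordinary convex hulls. So an ultralimit of convex sets contains the hull of each of its finite subsets, and so does a ball of $\cP$. A hull is contractible: normalize its points $w$ by $\delta(w,x_1)=0$, and move them to $w\oplus(x_1+a)$ with $a$ increasing to $0$. Thus
\begin{equation}\label{hulls}
\text{$\hull(N)$ is contractible, grows with $N$, and has diameter $\le 2\operatorname{diam}N$.}
\end{equation}

\begin{lemma}\label{fill}
There is a constant $c_0$, depending only on $\Phi$, with the following property. If every point of a sphere of center $z$ and radius $R$ in an apartment is within $\eta$ of a finite set $N$, and $R\ge c_0\eta$, then $z\in\hull(N)$.
\end{lemma}

\begin{proof}
Triangulate the sphere with mesh $\eta$, and send each vertex to a point of $N$ within $\eta$ of it. By (\ref{hulls}) this extends, one skeleton at a time, to a map $g$ that sends each simplex into the hull of the images of its vertices. The map $g$ moves points by at most a constant times $\eta$. For large $c_0$, the geodesics of $\Delta$ give a homotopy from the inclusion to $g$ that misses $z$. Since $g$ is null-homotopic in $\hull(N)$, (B3) shows that $z\in\hull(N)$.
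\end{proof}

This proof applies to any other hull operation on a subset of $\cP$ that satisfies (\ref{hulls}). We will apply it to the tropical hull in $\R^m/\R(1,\dots,1)$, which is defined as above with $\oplus$ the coordinatewise maximum. That space carries the norm $\max-\min$.

The tropical hull of a finite set is a \textit{tropical polytope}. It is a union of cells of a finite arrangement of hyperplanes $y_i-y_j=\text{const}$ \cite{DS}. On an open cell of dimension $j$ the coordinates fall into $j+1$ \textit{blocks}, and two coordinates have a constant difference exactly when they are in the same block.

Given $x_1,\dots,x_m\in\cK$, put $\kappa_i(w)=\delta(x_i,w)$ and $\kappa=(\kappa_1,\dots,\kappa_m)$.

\begin{lemma}\label{poly}
Let $Y$ be a compact subset of a finite union of apartments. One can choose the $x_i$, including any given finite set, so that $\kappa$ maps $Y$ isometrically into a tropical polytope $T$ of dimension at most $r$. Moreover, for $w,w'\in\cK$ lying over $Y$,
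\begin{equation}\label{delta}
\delta(w,w')=\max_i\,(\kappa_i(w')-\kappa_i(w)).
\end{equation}
\end{lemma}

\begin{proof}
Take finitely many balls in apartments that cover $Y$. Let the $x_i$ include a fine net in much larger balls. By Lemma \ref{fill}, their hull $L$ contains balls of intermediate size.

Every $w\in L$ equals $\bigoplus_i(x_i-\kappa_i(w))$, since $-\kappa_i(w)$ is the largest $a$ with $x_i+a\le w$. This gives (\ref{delta}) on $L$, so $\kappa$ is an isometric embedding of $L$.

For $w,w'\in L$ put $w''=\bigoplus_i(x_i-\max(\kappa_i(w),\kappa_i(w')))$. Then $w''\le w$ and $w''\le w'$, which gives $\kappa(w'')\ge\max(\kappa(w),\kappa(w'))$. The opposite inequality holds by the definition of $w''$. So $\kappa(L)$ is closed under tropical hulls, and these give a second operation on $L$ satisfying (\ref{hulls}).

Let $T$ be the tropical hull of a fine net in the intermediate balls. By Lemma \ref{fill} it contains $\kappa(Y)$. It embeds in $\Delta$, so $\dim T\le r$ by (B2).
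\end{proof}

Now let $B$ be an open ball in an apartment $A$. Apply Lemma \ref{poly} to its closure, and let $\Sigma$ be the part of $B$ that lies in the $(r-2)$-skeleton of $T$. The set $\Sigma$ has $(r-1)$-dimensional measure zero. So $B-\Sigma$ is connected, and almost every segment in $B$ misses $\Sigma$.

\begin{lemma}\label{chart}
Each point of $B-\Sigma$ has a connected neighborhood $O$ in $A$, and indices $i_0,\dots,i_r$, such that $\tau=(\kappa_{i_0},\dots,\kappa_{i_r})$ is an isometry from $O$ onto an open subset of $\E$. Over $O$, every $\kappa_i$ is of the form $\tau_l+\text{const}$, or is the maximum of two such functions.
\end{lemma}

\begin{proof}
If the point $z$ lies in an $r$-cell, then $B$ is open in that cell near $z$, by invariance of domain. Take one index from each block.

Suppose that $z$ lies in an $(r-1)$-cell $Z$. Near $z$, the polytope $T$ is a union of half-spaces bounded by $Z$. Each is obtained from $Z$ by raising the coordinates in a proper nonempty subset $J$ of one block. The set $B$ meets each open half-space, near $z$, in an open and closed subset. As $B$ is a manifold, it consists there of exactly two closed half-spaces, given by sets $J_1\ne J_2$.

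For small $a,b>0$, the polytope contains $z+\max(a1_{J_1},b1_{J_2})$. So the vector $\max(a1_{J_1},b1_{J_2})$ is constant on all blocks but one, and takes at most two values on that block. Taking $a>b$ and then $a<b$, we see that $J_1$ and $J_2$ lie in one block and cover it.

Choose $i_0\in J_1-J_2$, $i_1\in J_2-J_1$, and one index in each of the other $r-1$ blocks. Measured from $z$, the coordinates in $J_1-J_2$, $J_2-J_1$ and $J_1\cap J_2$ are then $\tau_0$, $\tau_1$ and $\max(\tau_0,\tau_1)$. So $\tau$ is a coordinate system on the two half-spaces, and it is an isometry by (\ref{delta}).
\end{proof}

We call $(O,\tau)$ a \textit{chart}.

\begin{theorem}\label{cone}
The Weyl group of $X$ has type $A_r$. Every apartment $A$ can be identified affinely with $\E$, so that its walls are the hyperplanes $t_l-t_{l'}=\text{const}$, and so that there is a lift $s:\R^{r+1}\to\cK$ of $A$ with
\[
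\delta(s(t),s(t'))=\max_l\,(t_l-t'_l).
\]
In particular, $d$ is the norm of $\E$ on $A$.
\end{theorem}

\begin{proof}
Let $(O,\tau)$ be a chart and let $H$ be a wall that meets $O$. Take a second apartment $A'$ through $H$, as in (B1). Apply Lemma \ref{poly} to large balls in $A$ and $A'$, keeping the old points $x_i$ among the new ones.

No point of $H\cap O$ lies in an $r$-cell of the new polytope, since $A$ and $A'$ would coincide near it by invariance of domain. On a cell of lower dimension there are at most $r$ blocks, so two of the $r+1$ functions $\tau_l$ have a constant difference. Therefore $\tau(H\cap O)$ lies in a finite union of hyperplanes $\tau_l-\tau_{l'}=\text{const}$.

The map $\tau$ is bi-Lipschitz for the Euclidean metric of $A$, so it has an invertible derivative almost everywhere. Through every point there is a wall parallel to each mirror. Hence the derivative maps the mirrors of the Weyl group injectively to the $r(r+1)/2$ mirrors of $A_r$. Every other irreducible Weyl group of rank $r$ has more mirrors than this. So the type is $A_r$, and we can identify $A$ with $\E$, with coordinate $w$.

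A linear map that permutes the mirrors of $A_r$ is a multiple of a permutation of the coordinates. So $\tau$ has a conformal derivative almost everywhere, that is, it is 1-quasiconformal. It is therefore smooth, by Weyl's lemma if $r=2$ and by \cite{G} if $r\geq3$. After reordering the indices $i_l$, its derivative is a scalar function times the identity. As $r\ge2$, equality of mixed partial derivatives makes that function constant. Thus $\tau=cw+\text{const}$ with $c\ne0$.

On an $r$-cell, two overlapping charts differ by a permutation and a translation. For $r\ge 2$, only the trivial permutation acts on $\E$ as a scalar. So the permutation is trivial, and $c$ is the same for all charts of the connected set $B-\Sigma$. We take $t=-cw$ as the new coordinate on $A$.

Each chart has a lift $s_O$ with $\kappa_{i_l}(s_O(t))=-t_l+\text{const}$, and these lifts differ by locally constant functions on overlaps. Let $s^0$ be the lift of $B$ with $\kappa_1(s^0(t))=-t_0$, and write $s_O=s^0+\psi_O$. The differentials $d\psi_O$ define a bounded closed 1-form on $B-\Sigma$. Since $\Sigma$ is closed in $B$ and has $(r-1)$-dimensional measure zero, the form is closed on all of $B$, as a distribution. So it equals $d\psi$ for a Lipschitz function $\psi$. Put $s=s^0+\psi$.

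By Lemma \ref{chart}, each $\kappa_i\circ s$ is locally convex away from $\Sigma$. It is therefore convex on almost every segment, and so on all segments. Its differential is almost everywhere one of the $-dt_l$, so (\ref{delta}) gives $\delta(s(t),s(t'))\le\max_l(t_l-t_l')$.

For $t$ outside $\Sigma$ and for each $l$, some $\kappa_i\circ s$ has differential $-dt_l$ at $t$. By convexity $\kappa_i(s(t'))-\kappa_i(s(t))\ge t_l-t'_l$. This gives the opposite inequality, which extends to all $t$ by continuity.

This proves the theorem over $B$. The sums $\delta(x,y)+\delta(y,z)+\delta(z,x)$ depend only on the points of $\cP$, and for $r\geq2$ they determine $c$. Then $\delta$ determines $s$ up to a constant. So the lifts over larger and larger balls can be made to agree.
\end{proof}

Only convexity was used in this section. So if the Weyl group of $X$ is not of type $A_r$, then $X$ is not even quasi-isometric to a convex subset of a Hilbert geometry.

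\section{Flats defining simplices.}

Theorem \ref{cone} describes $\Omega$ up to sublinear errors. To see the faces we need bounded errors.

\begin{lemma}\label{morse}
There are $D,\varepsilon>0$, depending only on $\Phi$, with the following property. Let $S\subset\Omega$ be convex, and let $p$ be a point of a flat $P$. If $\Phi$ maps the ball of center $p$ and radius $R$ in $P$ into the $\varepsilon R$-neighborhood of $S$, then $d(\Phi(p),S)\le D$.
\end{lemma}

\begin{proof}
Put $f(q)=d(\Phi(q),S)$ for $q\in P$, and let $M=3c_0$. We claim that there is a $D$ such that, whenever $f(q)>D$, some $q'\in P$ within $Mf(q)$ of $q$ has $f(q')\ge2f(q)$.

Otherwise there are counterexamples $(S_k,P_k,q_k)$ with $f(q_k)\to\infty$. Take the asymptotic cone with base points $q_k$ and scales $f(q_k)$. The limit of the $S_k$ is at distance 1 from the base point. It is within distance 2 of every point of the sphere of radius $M$ in the limit apartment, so a finite subset of it is within distance 3. This contradicts Lemma \ref{fill}.

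Now take $\varepsilon<1/(2M)$. If $f(p)>D$, the claim gives a sequence of points, starting at $p$, along which $f$ at least doubles at each step. While the sequence stays in the ball we have $f\le\varepsilon R$, so the next point is within $2M\varepsilon R<R$ of $p$. Hence it never leaves the ball, although $f$ is unbounded on it. This is a contradiction.
\end{proof}

\begin{lemma}\label{simplex}
For every flat $P$ there is an $r$-simplex $S$ whose $D$-neighborhood contains $\Phi(P)$.
\end{lemma}

\begin{proof}
Take the asymptotic cone with a fixed base point $o\in P$ and scales $\lambda_k=k$. Let $s$ be the lift of the limit $A$ of $P$ given by Theorem \ref{cone}, with $s(0)$ over the base point. Let $q_0,\dots,q_r$ be the images under $s$ of the standard basis vectors.

For each $l$ there is a functional $h_l$ which, after adding a constant, satisfies $h_l(s(t))=t_l$ on the cube $[-1,1]^{r+1}$. To see this, let $a$ have $l$-th coordinate $1$ and all others $-1$. Choose $h_l$ with $h_l(s(a))-h_l(s(-a))=\delta(s(a),s(-a))=2$, and make $h_l(s(a))=1$. For $t$ in the cube we have $\delta(s(a),s(t))=1-t_l$ and $\delta(s(t),s(-a))=1+t_l$. These force $h_l(s(t))=t_l$.

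We claim that $s(t)$ is in the hull of the $q_l$ when all $|t_l|<1/2$. Put $y=\bigoplus_l(q_l-1+t_l)$, so that $y\le s(t)$. If $y\ne s(t)$, some functional $h$ has $h(s(t))>h(y)$. For small $a_l,b\ge0$, consider the points
\[
\bigoplus_l(q_l-1+t_l+a_l)\ \oplus\ (s(t)-b).
\]
On them $h_l=t_l+a_l$ and $h=h(s(t))-b$. Those with $a_0=0$ therefore form an $(r+1)$-cube in $\cP$, against (B2). This proves the claim.

On the other hand, at each point of the hull of the $q_j$ with $j\ne l$, some $h_j-h_l$ equals 1. So this smaller hull is at distance at least 1 from the base point.

Represent $q_l$ by points $q_{l,k}\in\Phi(P)$, and let $S_k$ be the convex hull of $q_{0,k},\dots,q_{r,k}$. By the claim, there is a $\rho>0$ such that $\Phi$ maps the ball of center $o$ and radius $\rho k$ in $P$ to within $o(k)$ of $S_k$, along $\omega$. By Lemma \ref{morse}, for each $p\in P$ we have $d(\Phi(p),S_k)\le D$ for $\omega$-almost all $k$.

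Let $e_l\in C$ be the $\omega$-limit of $q_{l,k}$. The convex hull of the $e_l$ comes within $D$ of every $\Phi(p)$, so their sum is interior. The convex hull of any $r$ of the $q_{l,k}$ is at distance at least $k/2$ from $\Phi(o)$, for $\omega$-almost all $k$. So the sum of any $r$ of the $e_l$ lies in $\partial K$, and the $e_l$ span the required simplex.
\end{proof}

A quasi-isometric embedding of $\R^r$ in itself is coarsely onto. So whenever $\Phi(P)$ lies in a bounded neighborhood of an $r$-simplex $S$, the two sets are at finite Hausdorff distance. We then call $S$ a \textit{companion} of $P$.

The ideal boundary of $X$ is a thick spherical building, whose apartments are the boundaries $\partial P$ of the flats. By Theorem \ref{cone} it has type $A_r$, so it is the flag complex of a projective space of dimension $r$ \cite{T}.

\begin{theorem}\label{lattice}
The face lattice of $K$ is the lattice of subspaces of a projective space of dimension $r$.
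\end{theorem}

\begin{proof}
Let $\Psi$ be a coarse inverse of $\Phi$. Say that the face generated by $p$ \textit{points to} an ideal point $v$ of $X$ if $\Psi(\rho_p(t))$ converges to $v$. By Lemma \ref{basic} this depends only on the face.

\textit{The faces of a companion.} Let $S$ be a companion of $P$. In any asymptotic cone with a fixed base point, $S$ and $P$ have the same limit $A$. This gives two isometric identifications of $(A,d)$ with $\E$: one from $S$ and one from Theorem \ref{cone}. By the Mazur--Ulam theorem they differ by a linear isometry. It permutes the linear forms $t_l-t_{l'}$ that define the unit ball, so it preserves the decomposition into Weyl chambers.

In the coordinates of $S$, the straight ray to $F_I$ has direction $1_I$. These directions are the edges of the Weyl chambers, and the chambers correspond to the maximal chains of sets $I$. As the scales are arbitrary, every accumulation point in $\partial P$ of the image of this ray under $\Psi$ is a vertex. The accumulation set is connected, so $F_I$ points to a single vertex. We obtain a bijection from the faces of $S$ to the vertices of $\partial P$, under which chains correspond to simplices.

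\textit{Every proper nonzero face is a face of a companion.} Let $p$ generate the face. Choose a flat $P_k$ through $\Psi(\rho_p(0))$ and $\Psi(\rho_p(k))$, and a companion $S_k$ as in Lemma \ref{simplex}. By Lemma \ref{basic}(a), $\rho_p([0,k])$ is within a uniform distance of $S_k$.

Along a subsequence, the $P_k$ converge to a flat $P$ and the vertices of the $S_k$ converge in $C$. The limit vertices span an $r$-simplex $S$, and both $\Phi(P)$ and $\rho_p$ lie in a bounded neighborhood of $S$. Now apply Lemma \ref{basic}(b).

\textit{Only one face points to a given vertex $v$.} Suppose that $F_1$ and $F_2$ point to $v$, and are faces of companions $S_1$ and $S_2$ of flats $P_1$ and $P_2$. Since the building is thick, there are further flats $P_3,\dots,P_n$ such that $v$ is the only vertex common to all the $\partial P_i$. Choose companions $S_i$ for them.

A geodesic ray to $v$ stays at bounded distance from each $P_i$. So for large $D'$, the intersection of the closed $D'$-neighborhoods of the $S_i$ is unbounded. It is convex, so it contains a straight ray. The corresponding face $G$ is a face of every $S_i$. It points to a vertex of every $\partial P_i$, hence to $v$. But $S_1$ and $S_2$ each have only one face that points to $v$, so $F_1=G=F_2$.

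We now have a bijection between the proper nonzero faces and the vertices of the building. Any two vertices lie in an apartment, so two faces are comparable exactly when their vertices are incident.

On each apartment, the order of the faces is either the inclusion of subspaces or its reverse. The alternative is the same for apartments that share a chamber. Any two chambers lie in an apartment, so it is the same everywhere. The face lattice is therefore that of the projective space or that of its dual.
\end{proof}

\section{Face lattices and Hermitian matrices.}

In this section we assume only the conclusion of Theorem \ref{lattice}, with $r\geq2$. So the faces have a rank with $rk(F\vee G)+rk(F\wedge G)=rk(F)+rk(G)$, and $K$ has rank $r+1$. Faces of rank 2 and 3 are called \textit{lines} and \textit{planes}, and each line has at least three extreme rays.

That $K$ must be Hermitian was proved in \cite{LNT} for bodies of dimension 5, and posed there as a question. For projective planes whose lines are ovoids with unique tangent hyperplanes, the Veronese embeddings are characterized in \cite{KSV} and \cite{DV}. As in that work, we project from the span of a maximal proper subspace.

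Fix a face $F$ of rank $r$, and let $U$ be its span. As $F$ is maximal, it is the zero set in $K$ of a linear form $\xi\ge0$. An \textit{extreme vector} is a nonzero vector on an extreme ray.

\begin{lemma}\label{quad}
There are a decomposition $V=\R x_0\oplus W\oplus U$ and a quadratic map $Q:W\to U$ such that $K$ is the closure of
\[
\{tx_0+w+y:\ t>0,\ w\in W,\ y\in U,\ ty-Q(w)\in F\}.
\]
Here $t=\xi$, and the extreme vectors with $\xi=1$ are the vectors $x_0+w+Q(w)$.
\end{lemma}

\begin{proof}
Every $z\in K-F$ is the sum of an extreme vector $x$ and a vector $y\in F$. Indeed, take $y$ maximal among the elements of $F$ below $z$. The face generated by $z-y$ meets $F$ only in $0$, so it has rank 1.

Two distinct extreme vectors $x,x'$ outside $F$ cannot differ by an element of $U$. Otherwise $x-x'\notin\pm F$, as they are extreme. So the straight line in this direction through a relatively interior point of $F$ meets $F$ in a bounded segment. Its endpoints satisfy $b+\lambda x'=b'+\lambda x$ with $\lambda>0$. The face generated by this vector contains $b$, $b'$ and $x$, so it is $K$. But it is generated by $b'$ and $x$, so its rank is at most $(r-1)+1$. This is a contradiction.

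Choose an extreme vector $x_0$ with $\xi(x_0)=1$, and a complement $W$ of $U$ in $\ker\xi$. By the above, the extreme vectors with $\xi=1$ form a graph
\[
x(w)=x_0+w+f(w),\qquad w\in\mathcal O\subset W,\quad f(w)\in U,
\]
and the slice $\xi=1$ of $K$ is this graph plus $F$.

For a face $G\not\subset F$, the set of $w$ with $x(w)\in G$ is the projection of the slice of $G$, so it is convex. It is open in its affine hull, because $x(w)$ and $G\cap F$ generate $G$. In particular $\mathcal O$ is open and convex. The function $f$ is convex for the order given by $F$, so it is continuous.

For an extreme ray $\sigma$ of $F$, let $\ell(w,\sigma)\subset\mathcal O$ be the set that corresponds to the line $x(w)\vee\sigma$. Let $W_\sigma(w)\neq0$ be the space of its directions. Two points of $\mathcal O$ lie in exactly one such set. So for fixed $w$, each nonzero vector of $W$ lies in exactly one $W_\sigma(w)$. Two lines of a plane that meet $F$ in different rays have a common extreme ray outside $F$.

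\textit{The space $W_\sigma(w)$ does not depend on $w$.} Let $0\ne u\in W_\sigma(w)$ and $w'\notin\ell(w,\sigma)$, and take $\sigma'$ with $u\in W_{\sigma'}(w')$. The set corresponding to the plane $x(w)\vee x(w')\vee\sigma$ contains $w'+\epsilon u$ for small $\epsilon$, so it contains $\ell(w',\sigma')$. If $\sigma'\ne\sigma$, then $\ell(w,\sigma)$ and $\ell(w',\sigma')$ meet at a point where both have the direction $u$. This is impossible, so $\sigma'=\sigma$. We write $W_\sigma$ from now on.

\textit{The set $\mathcal O$ is all of $W$.} Let $w,w+u\in\mathcal O$ with $0\neq u\in W_\sigma$. Take two other extreme rays $\sigma',\sigma''$ on a line of $F$ through $\sigma$. The sets $\ell(w,\sigma')$ and $\ell(w+u,\sigma'')$ meet at a point $w+u'$, where $u'\in W_{\sigma'}$ and $u-u'\in W_{\sigma''}$. Then $\ell(w+u',\sigma)$ meets $\ell(w+u,\sigma')$, necessarily at $w+u+u'$. Finally $\ell(w+u+u',\sigma'')$ meets $\ell(w,\sigma)$, necessarily at $w+2u$. So $w+2u\in\mathcal O$, and repeating this gives $\mathcal O=W$.

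\textit{The function $f$ is quadratic.} Put $\nabla_u f(w)=f(w+u)-2f(w)+f(w-u)$, which lies in $F$. For $u\in W_\sigma$, the vector $x(w+u)+x(w-u)=2x(w)+\nabla_uf(w)$ lies in the face $x(w)\vee\sigma$. Hence $\nabla_uf=\varphi_u\,y_\sigma$, where $y_\sigma$ generates $\sigma$ and $\varphi_u\ge0$ is a continuous function.

If $u'\in W_{\sigma'}$ and $\sigma'\ne\sigma$, then $\nabla_{u'}\nabla_uf=\nabla_u\nabla_{u'}f$ is a multiple of both $y_\sigma$ and $y_{\sigma'}$, so it vanishes. Thus $\varphi_u$ is affine and nonnegative on each straight line in the direction $u'$, and so it is constant there. These directions span $W$. Therefore $\nabla_uf$ is constant for every $u$, and $f$ is a polynomial of degree at most 2. We have $f(0)=0$, and we remove the linear part of $f$ by changing the complement $W$.
\end{proof}

\begin{theorem}\label{linear}
If the face lattice of $K$ is the lattice of subspaces of a projective space of dimension $r\geq2$, then $K$ is linearly isomorphic to a Hermitian cone with $n=r+1$.
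\end{theorem}

\begin{proof}
In the coordinates of Lemma \ref{quad}, the maps
\[
(t,w,y)\mapsto(t,\ w+tv,\ y+2Q(v,w)+tQ(v)),\qquad g_a(t,w,y)=(a^2t,aw,y),
\]
with $v\in W$ and $a>0$, are automorphisms of $K$. They fix $F$ pointwise, and together they act transitively on the extreme vectors outside $F$. This holds for every face $F$ of rank $r$.

Call $r+1$ extreme vectors a \textit{basis} if they generate the face $K$. Subtracting from a point the largest possible multiple of an extreme vector of its face lowers the rank of that face. So every interior point is the sum of a basis. Any two bases are connected by exchanging one vector at a time, and each exchange is realized by one of the automorphisms above. Hence $K$ is homogeneous.

The automorphisms act irreducibly on $V$. To see this, let $z\ne0$ belong to an invariant subspace. A straight line in the direction $z$ through an interior point meets $\partial K$, so it meets some face $F$ of rank $r$. For this face $\xi(z)\ne0$. The subspace contains $\lim_{a\to\infty}a^{-2}g_az=\xi(z)x_0$. So it contains all the extreme vectors, and it equals $V$.

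The automorphism group of $K$ is therefore reductive, and a homogeneous cone with reductive automorphism group is self-dual \cite{Vi}. The irreducible homogeneous self-dual cones of rank at least 3 are the Hermitian cones \cite{FK}.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be an irreducible symmetric space of noncompact type and rank $r\ge2$, and let $C$ be a convex body. The Hilbert geometry of $C$ is quasi-isometric to $X$ if and only if the following two conditions hold, for $\mathbb F=\R,\mathbb C$ or $\mathbb H$, or for $\mathbb F=\mathbb O$ and $r=2$.

(a) Up to scale, $X$ is the symmetric space of $SL_{r+1}(\mathbb F)$.

(b) $C$ is projectively equivalent to the set of positive semidefinite Hermitian matrices of size $r+1$ and trace 1 over $\mathbb F$.
\end{theorem}

\begin{proof}
The conditions are sufficient by Example \ref{herm}. Conversely, a quasi-isometry gives (b) by Theorems \ref{lattice} and \ref{linear}. Then $X$ is quasi-isometric to the symmetric space of $SL_{r+1}(\mathbb F)$. Quasi-isometric irreducible symmetric spaces of rank at least 2 agree up to scale \cite{KL}, which gives (a).
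\end{proof}

\bigskip

Question 1: \textit{Which convex bodies are quasi-isometric to a product of irreducible symmetric spaces of rank at least 2?}

\medskip

By Example \ref{soft} they need not be symmetric. Our proof does not cover this case, because a linear map that preserves a reducible pattern of walls need not be conformal.

\bigskip

Question 2: \textit{If $K$ is not a direct sum and every segment of $\Omega$ lies in a simplex of dimension at least 2, is $K$ a Hermitian cone?}

\medskip

This would remove the group from the theorem of \cite{Z}.

\end{document}
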